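\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\sqf}{\mathrm{sf}}

\title{Cohen--Lenstra averages at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
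\subjclass[2020]{11R29, 11R58, 11G20, 14G17, 14M10}
\keywords{Cohen--Lenstra heuristics, function fields, Artin--Schreier covers,
complete intersections}

\begin{document}

\begin{abstract}
We determine the average size of the $p$-torsion in the relative $S$-class
groups of quadratic extensions of any global function field of characteristic
$p\geq 5$ whose field of constants has at least $p^{36}$ elements. The answer is
the one predicted by the Cohen--Lenstra heuristics, and it holds with a power
saving and under any finite set of local conditions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we study the $p$-parts of the class groups of quadratic extensions
of a fixed global function field $F$, where $p$ is the \emph{characteristic} of
$F$. The heuristics of Cohen--Lenstra and Cohen--Martinet \cite{CL84,CM90}
predict the average number of surjections from such a class group onto a finite
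abelian group $H$ of odd order, known as the $H$-moment. We prove this
prediction for $H=\bZ/p$, when $p\geq5$ and the field of constants is large.

Moments with $|H|$ prime to $p$ are usually studied through a Hurwitz space,
which is finite \'etale over a space of branch divisors and may be compared with
its complex analogue. This comparison breaks down for $H=\bZ/p$, as the number
of geometric $\bZ/p$-covers of a curve jumps with its $p$-rank. We instead fibre
the moduli space in the other direction, fixing the Artin--Schreier class of the
cover and letting the branch divisor move. Most fibres turn out to be complete
intersections which are smooth outside high codimension, so that their
cohomology vanishes in a linear range of degrees.

\subsection{Relative class groups}

Let $X$ be a smooth projective geometrically connected curve over a finite field
$\bF_q$ of odd characteristic $p$, with function field $F$, and let $S$ be a
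finite (perhaps empty) set of places of $F$. For a quadratic extension $K/F$,
write $\Cl_S(K)$ for the quotient of the divisor class group of $K$ by the
classes of the places above $S$. We are interested in the finite $p$-group
\[
\Cl_S(K)^-\subset \Cl_S(K)\otimes\bZ_p
\]
on which the non-trivial automorphism of $K/F$ acts by $-1$. This is the
$p$-part of the relative $S$-class group.

Choose a finite set of places $T\supset S$, and a quadratic \'etale
$F_v$-algebra $K_v$ for each $v\in T$. For even $n>0$, let $\cK_n$ be the set of
isomorphism classes of quadratic extensions $K/F$ whose discriminant has degree
$n$ and which satisfy $K\otimes_FF_v\cong K_v$ for all $v\in T$. Let $u$ be the
number of $v\in S$ for which $K_v$ is split.

\begin{theorem}\label{thm:main}
Suppose that $p\geq5$ and that $\theta:=\frac{p+3}{2}\,q^{-1/36}$ is less than
$1$, as is the case if $q\geq p^{36}$. Then, as $n\to\infty$ through even
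integers,
\[
\frac{1}{\#\cK_n}\sum_{K\in\cK_n}\#\Cl_S(K)^-[p]=1+p^{-u}+O(\theta^{3n/2}),
\]
where the implied constant depends only on $X$ and $T$.
\end{theorem}

A non-trivial finite abelian $p$-group has at least $p-1$ elements of order $p$,
so the following is immediate.

\begin{corollary}\label{cor:main}
Under the same hypotheses, the proportion of $K\in\cK_n$ with $\Cl_S(K)^-=0$ has
lower limit at least $1-\frac{1}{p^u(p-1)}$.
\end{corollary}

For $F=\bF_q(x)$ and $|H|$ prime to $2q$, Ellenberg--Venkatesh--Westerland
\cite{EVW16} estimated the $H$-moment up to an error tending to zero with $q$,
and Landesman--Levy \cite{LL24} determined it exactly for $q$ large in terms of
$H$. The case of the characteristic was raised by
Cais--Ellenberg--Zureick-Brown \cite{CEZB13}. They showed that the rational
$p$-torsion of a random polarised $p$-divisible group has the Cohen--Lenstra
distribution, and asked how far hyperelliptic Jacobians follow this model. Their
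experiments indicate that the proportion of ordinary curves does \emph{not}
follow it; see \cite{GTW24} for the case $p=3$. For fixed genus and
$q\to\infty$, see \cite{Ach14}.

The average size of the $3$-torsion is given by the theorems of
Davenport--Heilbronn \cite{DH71} and Datskovsky--Wright \cite{DW88}, which
Bhargava--Shankar--Wang \cite{BSW15} have extended to all characteristics,
including $3$. These rely on the parametrisation of cubic rings. As far as we
know, for a fixed $F$ of characteristic $p\geq5$ the average in Theorem
\ref{thm:main} was not previously known even to be bounded. Its behaviour under
local conditions agrees with the conjectures discussed by Wood \cite{Woo18}.

\subsection{Artin--Schreier classes}

A quadratic extension with discriminant of degree $n$ is given by a line bundle
$L$ of degree $n/2$ on $X$ and a section $f$ of $L^2$ with no repeated zeros.
Put $k=(p-1)/2$. By Artin--Schreier theory, homomorphisms
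$\Cl_\varnothing(K)^-\to\bZ/p$ correspond to solutions of
\begin{equation}\label{eq:intro}
\alpha^pf^k=\alpha,\qquad \alpha\in H^1(X,L^{-1}).
\end{equation}
The vector space containing $\alpha$ does not depend on $f$. For fixed $\alpha$
we may therefore read \eqref{eq:intro} as a system of about $n/2$ equations of
degree $k$ in the roughly $n$ coordinates of $f$. If these behave independently
for most $\alpha$, then on average $f$ has one non-zero solution.

\begin{example}
For the curve $y^2=f(x)$ with $\deg f=2m+1$, a class is a Laurent polynomial
$\alpha=\alpha_1x^{-1}+\cdots+\alpha_mx^{-m}$. Equation \eqref{eq:intro} asks
that the coefficient of $x^{-i}$ in $\alpha^pf^k$ be $\alpha_i$ for
$1\leq i\leq m$, that is, that $\alpha$ be fixed by the Hasse--Witt operator.
\end{example}

\subsection{Critical cones}

We measure the independence of the equations by the dimension $\sigma(\alpha)$
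of the locus where their leading forms vanish and have dependent differentials,
which we call the \emph{critical cone}. When it is small, the work of Hooley and
Katz \cite{Hoo91}, together with Katz's exponential bound for Betti numbers
\cite{Kat01}, counts the solutions. This way of obtaining a power saving over a
fixed large finite field is modelled on work of Sawin \cite{Saw21}.

The new ingredients are two geometric estimates. Proposition \ref{prop:rare}
says that the classes with $\sigma(\alpha)\geq\sigma$ lie in a set of dimension
about $\frac23(n-\sigma)$. Proposition \ref{prop:rank} says that for
\emph{every} non-zero $\alpha$, the solutions $f$ without repeated zeros have
codimension at least about $n/4$. Both are proved by differentiating a rational
approximation, which eliminates the $p$th power $\alpha^p$. This device is
familiar from Diophantine approximation in positive characteristic, see e.g.\
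\cite{Vol88}.

\subsection{Limitations}

We obtain only the $\bZ/p$-moment, and not the distribution of $\Cl_S(K)^-$.
Fixing two classes would impose about as many equations as there are variables,
so the $(\bZ/p)^2$-moment needs a further idea. The exponent $36$ has not been
optimised, but the Betti numbers which arise grow like a power of $p^n$ and the
method does not reach $q=p$.

\subsection{Guide for the reader}

Part \ref{part:points} concerns arbitrary systems of equations and assembles
known techniques; a reader who accepts Theorem \ref{thm:count} need only note
Definition \ref{def:critical}, Lemma \ref{lem:dimension}, and Section
\ref{sec:bezout}. Part \ref{part:classes} contains the two estimates above. In
Part \ref{part:averages} they are combined with a sieve to prove Theorem
\ref{thm:main}.

\part{Points on affine complete intersections}\label{part:points}

In this first part we count the solutions of a system of equations of equal
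degree, uniformly over all affine subspaces. Throughout, $V$ and $W$ are
$\bF_q$-vector spaces of dimensions $N$ and $s\geq1$, and $\Phi\colon V\to W$ is
a homogeneous polynomial map of degree $k\geq2$. We write $\overline V$ and
$\overline W$ for the base changes to $\overline\bF_q$. Varieties are considered
over $\overline\bF_q$, and $\#Z$ denotes the number of points of $Z$ with
coordinates in $\bF_q$.

\section{Critical cones}

\subsection{The definition}

\begin{definition}\label{def:critical}
The \emph{critical cone} $\Sigma(\Phi)\subset\overline V$ consists of those $f$
such that $\Phi(f)=0$ and the differential
$d_f\Phi\colon\overline V\to\overline W$ is not surjective. We write
$\sigma(\Phi)$ for its dimension.
\end{definition}

This is a closed cone. It contains $0$ because $k\geq2$, so
$\sigma(\Phi)\geq0$.

\begin{lemma}\label{lem:dimension}
If $\Psi\colon V\to W$ is a polynomial map of degree less than $k$, then the
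zero set of $\Phi+\Psi$ has dimension at most $\max(N-s,\sigma(\Phi))$.
\end{lemma}

\begin{proof}
The cone $\Phi^{-1}(0)$ is smooth of dimension $N-s$ away from $\Sigma(\Phi)$,
so it satisfies this bound. If $Z$ is a positive-dimensional component of the
zero set of $\Phi+\Psi$, then its projective closure meets the hyperplane at
infinity in a subset of $\bP(\Phi^{-1}(0))$ of dimension $\dim Z-1$.
\end{proof}

\subsection{Linear sections}

We shall twice use the following observation.

\begin{lemma}\label{lem:cones}
Let $C,C'\subset\overline V$ be non-empty closed cones, and let $c\geq0$ satisfy
$\dim C>\dim C'+c$. Then $\bP(C)$ contains an irreducible closed subvariety of
dimension $c$ which is disjoint from $\bP(C')$.
\end{lemma}

\begin{proof}
A general linear subspace of codimension $\dim C'$ misses $\bP(C')$, and meets
$\bP(C)$ in dimension at least $\dim C-1-\dim C'\geq c$.
\end{proof}

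The next lemma is a form of the well-known fact that a hyperplane is tangent to
a smooth non-degenerate complete intersection at only finitely many points, a
special case of Zak's theorem on tangencies; see \cite[\S7]{FL81}.

\begin{lemma}\label{lem:sections}
If $V'\subset V$ is a linear subspace of codimension $c$, then
$\sigma(\Phi|_{V'})\leq\sigma(\Phi)+c$.
\end{lemma}

\begin{proof}
By induction we may suppose that $V'$ is the kernel of a non-zero linear form
$\lambda$. If the inequality fails, then by Lemma \ref{lem:cones} there is an
integral projective curve $Y\subset\bP(\Sigma(\Phi|_{V'}))$ disjoint from
$\bP(\Sigma(\Phi))$. For $[f]\in Y$ the map $d_f\Phi$ is surjective but its
restriction to $\overline{V'}$ is not, so there is a unique
$h(f)\in\overline W^\vee$ with $h(f)\circ d_f\Phi=\lambda$. The coordinates of
$h(f)$ are regular functions on the punctured cone over $Y$, homogeneous of
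degree $1-k$. They are thus sections of $\cO_Y(1-k)$, and vanish since $k\geq2$.
This contradicts $\lambda\neq0$.
\end{proof}

\section{Counting points}

\subsection{Upper bounds}\label{sec:bezout}

We need the following standard facts about degrees of affine varieties, for
which see e.g.\ \cite{Hei83}.
\begin{itemize}
\item[(B1)] If a closed subset of $\bA^N$ is defined by $r$ equations of degree
at most $e\geq1$, then the degrees of its irreducible components sum to at most
$e^{\min(r,N)}$.
\item[(B2)] An irreducible closed subset $Z\subset\bA^N$ has
$\#Z\leq\deg(Z)\,q^{\dim Z}$.
\item[(B3)] The closure of the image of such a $Z$ under a linear map has degree
at most $\deg(Z)$.
\end{itemize}
For (B1), note that by B\'ezout's inequality imposing an equation cannot
increase the sum of $\deg(Z)e^{\dim Z}$ over the components $Z$, and that every
component has dimension at least $N-r$. For (B2), induct on $\dim Z$ by
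intersecting with the $q$ rational level sets of a non-constant coordinate; this
does not require $Z$ to be defined over $\bF_q$.

\subsection{Asymptotics}

Cohomology is taken with $\bQ_\ell$-coefficients, for a prime $\ell\nmid q$. We
use the Grothendieck--Lefschetz trace formula and three further results.
\begin{itemize}
\item[(C1)] Let $Y$ be a projective complete intersection of dimension $m\geq1$
whose singular locus has dimension at most $\delta$, where
$-1\leq\delta\leq m-2$. For $m+\delta+2\leq i\leq2m$, the group $H^i(Y)$ is zero
if $i$ is odd and is one-dimensional, hence spanned by a power of the hyperplane
class, if $i$ is even. See Katz's appendix to \cite{Hoo91}, or
\cite[\S\S2--3]{GL02}.
\item[(C2)] If $Z\subset\bA^N$ is defined by $s$ equations of degree at most
$k$, then $\sum_i\dim H^i_c(Z)\leq3(k+2)^{N+s}$ \cite[Theorem 12]{Kat01}.
\item[(C3)] If $Z$ is defined over $\bF_q$, then the eigenvalues of Frobenius on
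$H^i_c(Z)$ have absolute value at most $q^{i/2}$ \cite{Del80}.
\end{itemize}

In the rest of this section $Z$ is the zero set of $\Phi+\Psi$, where
$\Psi\colon V\to W$ is a polynomial map of degree less than $k$.

\begin{lemma}\label{lem:count}
Let $\sigma$ be an integer with $\sigma(\Phi)\leq\sigma\leq N-s-2$. Then
\[
|\#Z-q^{N-s}|\leq3(k+2)^{N+s}q^{(N-s+\sigma+1)/2}.
\]
\end{lemma}

\begin{proof}
Put $m=N-s$. Homogenising the equations to degree $k$ defines a subscheme
$Y\subset\bP^N$, whose intersection $Y_\infty$ with the hyperplane at infinity
is cut out by $\Phi$. By Lemma \ref{lem:dimension}, $Y_\infty$ is a complete
intersection of dimension $m-1$, so $Y$ is one of dimension $m$. The singular
locus of $Y_\infty$ is $\bP(\Sigma(\Phi))$, of dimension at most $\sigma-1$. It
contains every singular point of $Y$ at infinity, so the singular locus of $Y$
has dimension at most $\sigma$.

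For $i\geq m+\sigma+2$ consider the exact sequence
\[
H^{i-1}(Y)\longrightarrow H^{i-1}(Y_\infty)\longrightarrow H^i_c(Z)
\longrightarrow H^i(Y)\longrightarrow H^i(Y_\infty).
\]
By (C1) the first map is surjective, and the last map is injective if $i<2m$.
Thus $H^i_c(Z)=0$ for $m+\sigma+2\leq i<2m$, and $H^{2m}_c(Z)=\bQ_\ell(-m)$. The
claim now follows from the trace formula, (C2), and (C3).
\end{proof}

\begin{theorem}\label{thm:count}
Suppose that $\sigma:=\sigma(\Phi)\leq N-s$. Then for every affine subspace
$U\subset V$ we have
\[
|\#(Z\cap U)-q^{-s}\#U|\leq3(k+2)^{N+s}q^{(N-s+\sigma+1)/2}.
\]
\end{theorem}

\begin{proof}
Let $U$ be a translate of the linear subspace $V'$, of codimension $c$. Then
$Z\cap U$ is identified with the zero set of the sum of $\Phi|_{V'}$ and terms
of lower degree, and $\sigma(\Phi|_{V'})\leq\sigma+c$ by Lemma
\ref{lem:sections}. If $\sigma+c\leq N-c-s-2$, we apply Lemma \ref{lem:count}
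with $(N-c,\sigma+c)$ in place of $(N,\sigma)$.

Otherwise $c\geq c':=\lceil(N-s-\sigma-1)/2\rceil\geq0$, and we show that both
terms on the left obey the bound. Choose an affine subspace $U'\supset U$ of
codimension $c'$. By Lemmas \ref{lem:dimension} and \ref{lem:sections},
\[
\dim(Z\cap U')\leq\max(N-c'-s,\ \sigma+c')\leq(N-s+\sigma+1)/2.
\]
Hence $\#(Z\cap U)\leq k^sq^{(N-s+\sigma+1)/2}$ by (B1) and (B2). Also
$q^{-s}\#U\leq q^{N-c'-s}\leq q^{(N-s+\sigma+1)/2}$.
\end{proof}

\part{Artin--Schreier classes}\label{part:classes}

In this second part we set up the equations for unramified $\bZ/p$-covers and
study their singularities. We make the following standing assumptions.
\begin{itemize}
\item The characteristic is $p\geq5$, so that $k:=(p-1)/2\geq2$.
\item The curve $X$ has genus $g$ and canonical bundle $\omega$, and $S$ is
regarded as a reduced divisor.
\item $L$ is a line bundle on $X$ of degree $n/2$, where $n>8g+4$.
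\end{itemize}
We write tensor products of line bundles by juxtaposition, and put
\[
V:=H^0(X,L^2),\qquad W:=H^1(X,L^{-1}(-S)).
\]
By Riemann--Roch these have dimensions $N=n+1-g$ and $s=n/2+g-1+\deg S$.
Constants implied by $\ll$ and $O(-)$ may depend on $X$ (hence on $q$) and on
$S$, but not on $n$ or $L$.

\section{The equations}

\subsection{Class field theory}\label{sec:cft}

Call $f\in V$ \emph{squarefree} if it is non-zero and its divisor is reduced.
Such an $f$ makes $\cO_X\oplus L^{-1}$ into an algebra, whose spectrum is a
smooth double cover $\pi\colon C\to X$. We write $K_f$ for its function field,
and $u(f)$ for the number of places of $S$ which split in $K_f$. The $p$th power
map of $\cO_C$ acts on the summand $L^{-1}$ by $a\mapsto a^pf^k$.

For every $f\in V$ this formula defines a $p$-linear endomorphism of the sheaf
$L^{-1}(-S)$, and hence one of $W$, which we write as
$\alpha\mapsto\alpha^pf^k$.

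\begin{definition}
For $\alpha\in W$ let $\Phi_\alpha\colon V\to W$ be the homogeneous polynomial
map $f\mapsto\alpha^pf^k$ of degree $k$. Put
$\sigma(\alpha):=\sigma(\Phi_\alpha)$ and
\[
Z_\alpha:=\{f\in\overline V\mid\Phi_\alpha(f)=\alpha\}.
\]
We call $\alpha$ \emph{trivial} if it maps to zero in $H^1(X,L^{-1})$, and write
$\nu(f)$ for the number of non-trivial $\alpha\in W$ with $f\in Z_\alpha$.
\end{definition}

There are $q^{\deg S}$ trivial classes. We use the same formula to define
$\Phi_\alpha$ for $\alpha\in\overline W$.

\begin{lemma}\label{lem:cft}
If $f$ is squarefree then $\nu(f)=p^{u(f)}\left(\#\Cl_S(K_f)^-[p]-1\right)$.
\end{lemma}

\begin{proof}
Let $S'=\pi^{-1}(S)$, with ideal sheaf $\cI=\pi^*\cO_X(-S)$, and let $j$ be the
inclusion of its complement in $C$. The map $a\mapsto a^p-a$ is bijective on any
proper ideal of a henselian local ring of characteristic $p$, so the
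Artin--Schreier sequence restricts to an exact sequence of \'etale sheaves
\[
0\longrightarrow j_!\bZ/p\longrightarrow\cI
\xrightarrow{a\mapsto a^p-a}\cI\longrightarrow0.
\]
As $p$ is odd, passing to the $(-1)$-eigenspaces of the covering involution is
exact. We have $H^i(C,\cI)^-=H^i(X,L^{-1}(-S))$, which vanishes for $i=0$.
Therefore $H^1(C,j_!\bZ/p)^-$ is the group of $\alpha\in W$ with
$\alpha^pf^k=\alpha$. In the same way $H^1(C,\bZ/p)^-$ embeds compatibly into
$H^1(X,L^{-1})$. So $\nu(f)$ is the number of elements with non-zero image under
the middle map of the exact sequence
\[
0\to H^0(S',\bZ/p)^-\to H^1(C,j_!\bZ/p)^-\to H^1(C,\bZ/p)^-\to H^1(S',\bZ/p)^-,
\]
in which all schemes are taken over $\bF_q$. The first group has order
$p^{u(f)}$. By unramified class field theory \cite[Chapter VI]{Ser88} we have
$H^1(C,\bZ/p)=\mathrm{Hom}(\Pic(C),\bZ/p)$, and restriction to a closed point is
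evaluation on its class. Hence the kernel of the last map is
$\mathrm{Hom}(\Cl_S(K_f)^-,\bZ/p)$, which has order $\#\Cl_S(K_f)^-[p]$.
\end{proof}

\subsection{Adeles}

For the remainder of this part we work on $X\otimes\overline\bF_q$. An
\emph{adele} of a line bundle $M$ is a collection $(a_x)$ of formal Laurent
sections of $M$ at the closed points $x$, almost all of them regular. We say it
is \emph{bounded by} a divisor $\fd=\sum d_x\,x$ if
$\mathrm{ord}_x(a_x)\geq-d_x$ for all $x$, and \emph{integral} if it is bounded
by $0$. Recall from \cite[Chapter II]{Ser88} that $H^1(M(\fd))$ is the space of
adeles modulo rational sections and adeles bounded by $\fd$, and that the sum of
residues pairs it perfectly with $H^0(\omega M^{-1}(-\fd))$.

In particular $\overline W^\vee=H^0(\omega L(S))$. If the adele $a$ of $L^{-1}$
represents $\alpha$, then $\Phi_\alpha(f)$ is represented by $a^pf^k$, and
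\begin{equation}\label{eq:differential}
d_f\Phi_\alpha(v)\text{ is represented by }k\,a^pf^{k-1}v.
\end{equation}
Note that $k$ is invertible in $\bF_p$.

\begin{definition}
For an effective divisor $\fb$, let $W(\fb)\subset\overline W$ be the subspace
of classes represented by an adele bounded by $\fb$.
\end{definition}

This is the annihilator of $H^0(\omega L(-\fb))$, and has dimension at most
$\deg\fb+\deg S$. The trivial classes are those lying in $W(0)$.

\subsection{Differentiation}

Let $f\in\overline V$ and $j\geq0$. For an adele $z$ of $L^{2j-p}$ define, using
local trivialisations of $L$,
\[
D_j(z):=f\,dz-j\,z\,df.
\]
For $f\neq0$ this is $f^{j+1}d(z/f^j)$. A change of trivialisation multiplies
$z/f^j$ by a $p$th power, which commutes with $d$, so $D_j(z)$ is a well-defined
adele of $\omega L^{2j+2-p}$. It is rational if $z$ is, and has the following
properties.
\begin{itemize}
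\item[(D1)] $D_j(a^pf^j)=0$ for every adele $a$ of $L^{-1}$.
\item[(D2)] If $z$ is bounded by an effective divisor $\fd$, then $D_j(z)$ is
bounded by $2\fd$.
\item[(D3)] If $f\neq0$, and $z$ is rational with $D_j(z)=0$, then
$z=\rho^pf^j$ for a rational section $\rho$ of $L^{-1}$.
\end{itemize}
The first two are clear from the formulae, and the third holds because a
rational function on a curve over a perfect field has zero differential only if
it is a $p$th power.

\section{Singularities of the equations}

In this section we first locate the critical cone of $\Phi_\alpha$, then show
that it is small for most $\alpha$, and finally give a weaker estimate for
$Z_\alpha$ which is valid for all non-trivial $\alpha$.

\subsection{Locating the critical cone}

Fix adeles $a_1,\ldots,a_s$ representing an $\bF_q$-basis of $W$. We represent
the class $\alpha\in\overline W$ with coordinates $(\alpha_i)$ by
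$a=\sum\alpha_ia_i$. As $H^0(L^{-1}(-S))=0$, every adele of $L^{-1}$ is uniquely
the sum of a rational section, an adele bounded by $-S$, and a linear
combination of the $a_i$.

\begin{definition}
Let $A=A(\alpha,f)$ be the rational summand of $a^pf^k$, and put
$E=E(\alpha,f):=D_k(A)$. Define the closed cone
\[
I_\alpha:=\{f\in\overline V\mid\Phi_\alpha(f)=0\text{ and }E(\alpha,f)=0\}.
\]
\end{definition}

Each of $\Phi_\alpha(f)$, $A$, and $E$ takes values in a finite-dimensional
vector space and is linear in $(\alpha_1^p,\ldots,\alpha_s^p)$. As functions of
$f$ they are homogeneous polynomials of degrees $k$, $k$, and $k+1$
respectively. If $\Phi_\alpha(f)=0$ then
\begin{equation}\label{eq:A}
a^pf^k=A+\varepsilon,\qquad\text{with $\varepsilon$ bounded by $-S$}.
\end{equation}

\begin{lemma}\label{lem:critical}
We have $\sigma(\alpha)\leq\dim I_\alpha+c_0$, where
$c_0:=g+\dim H^0(\omega^2(S))$.
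\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{lem:cones} there is a projective variety
$Y\subset\bP(\Sigma(\Phi_\alpha))$ of dimension $c_0$ disjoint from
$\bP(I_\alpha)$, so that $E(\alpha,f)\neq0$ for all $[f]\in Y$. Let
\[
\widetilde Y\subset Y\times\bP(H^0(\omega L(S)))
\]
be the reduced closed subscheme of pairs $([f],[h])$ such that $h$ annihilates
the image of $d_f\Phi_\alpha$. It surjects onto $Y$, so has dimension at least
$c_0$.

At such a pair, \eqref{eq:differential} shows that the adele $ha^pf^{k-1}$ of
$\omega L^{-2}$ pairs to zero with $H^0(L^2)$. By duality,
\[
ha^pf^{k-1}=B+\varepsilon',\qquad
\text{with $B$ rational and $\varepsilon'$ integral}.
\]
This decomposition is unique, as $H^0(\omega L^{-2})=0$, so $B$ depends linearly
on the left-hand side. Multiplying it by $f$, and \eqref{eq:A} by $h$, we find
\[
\eta:=hA-Bf=\varepsilon'f-h\varepsilon.
\]
The first expression is rational and the second is integral, so
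$\eta\in H^0(\omega)$. Moreover $\eta$ is bihomogeneous of bidegree $(k,1)$ in
$(f,h)$. Its $g$ coordinates are therefore sections of the ample line bundle
$\cO(k,1)$ on $\widetilde Y$, and their reduced common zero locus
$\widetilde Y_0$ is non-empty, of dimension at least $c_0-g$.

On $\widetilde Y_0$ we have $h\varepsilon=\varepsilon'f$. By (D1) and
\eqref{eq:A} we have $E=-D_k(\varepsilon)$, so in local trivialisations
\[
hE=k\,h\varepsilon\,df-fh\,d\varepsilon
=f\cdot(k\,\varepsilon'df-h\,d\varepsilon).
\]
The second factor is bounded by $S$, so the rational section $Q:=hE/f$ lies in
$H^0(\omega^2(S))$. It depends regularly on $(f,h)$, since multiplication by $f$
is an injective linear map depending linearly on $f$, and it again has bidegree
$(k,1)$. Its $c_0-g$ coordinates must thus have a common zero on
$\widetilde Y_0$. At this point $hE=0$ and hence $E=0$, a contradiction.
\end{proof}

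If $f\neq0$ has divisor $\sum_{i=1}^te_ix_i$, with the $x_i$ distinct and
$e_i\geq1$, we put
\[
\fb_f:=\sum_{i=1}^t\left\lfloor\frac{e_i-1}{2}\right\rfloor x_i,
\qquad\text{so that}\qquad\deg\fb_f\leq\frac{n-t}{2}.
\]

\begin{lemma}\label{lem:denominator}
If $f\in I_\alpha$ is non-zero, then $\alpha\in W(\fb_f)$.
\end{lemma}

\begin{proof}
By (D3) we have $A=\rho^pf^k$ with $\rho$ rational, so by \eqref{eq:A} the adele
$(a-\rho)^pf^k$ is integral. If $a-\rho$ has a pole of order $\mu\geq1$ at a
point where $f$ vanishes to order $e\geq0$, then $p\mu\leq ke$. Since $p>2k$
this forces $2\mu<e$. So $a-\rho$, which represents $\alpha$, is bounded by
$\fb_f$.
\end{proof}

\subsection{Classes with a large critical cone}

\begin{proposition}\label{prop:rare}
Uniformly in the integer $\sigma\geq0$, we have
\[
\#\{\alpha\in W\mid\sigma(\alpha)\geq\sigma\}\ll(k+2)^{3n/2}q^{2(n-\sigma)/3}.
\]
\end{proposition}

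\begin{proof}
Put $j=\sigma-c_0$. If $j\leq0$ the claim follows from $\#W\ll q^{n/2}$, and if
$j>N$ the set is empty, so suppose that $1\leq j\leq N$. By Lemma
\ref{lem:critical} it is enough to count the $\alpha$ with
$\dim I_\alpha\geq j$.

Let $P_t\subset\bP(\overline V)$ be the locus of sections with exactly $t$
distinct zeros. A point of $\bP(\overline V)$ is determined by its divisor, so
$\dim P_t\leq t$. Choose a linear subspace $\Lambda\subset\overline V$ of
codimension $j-1$, general enough that
$\dim(\bP(\Lambda)\cap P_t)\leq t-j+1$ for each $t$ for which this intersection
is non-empty. Let $B_t\subset\overline W$ be the constructible set of those
$\alpha$ for which $\bP(I_\alpha)$ meets $\bP(\Lambda)\cap P_t$. If
$\dim I_\alpha\geq j$ then $\bP(I_\alpha)$ meets $\bP(\Lambda)$, so $\alpha$
lies in $B:=\bigcup_tB_t$.

We bound the dimension of a non-empty $B_t$ in two ways, using Lemma
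\ref{lem:denominator}. Firstly, each $[f]\in\bP(\Lambda)\cap P_t$ accounts only
for classes in $W(\fb_f)$, so
\[
\dim B_t\leq(t-j+1)+\frac{n-t}{2}+\deg S.
\]
Secondly, $B_t$ lies in the union of the $W(\fb)$ over all effective $\fb$ of
degree at most $(n-t)/2$. As effective divisors of degree $b$ form a variety of
dimension $b$,
\[
\dim B_t\leq(n-t)+\deg S.
\]
Adding two thirds of the first inequality to one third of the second eliminates
$t$, and gives
\begin{equation}\label{eq:dimB}
\dim B\leq\tfrac23(n-j+1)+\deg S.
\end{equation}

It remains to control degrees. Use the coordinates $\beta_i=\alpha_i^p$, which
changes neither dimensions nor numbers of $\bF_q$-points. The set of pairs
$(\beta,f)\in\bA^s\times\Lambda$ with $f\in I_\alpha$ is defined by equations of
degree at most $k+2$, so by (B1) the degrees of its components sum to at most
$(k+2)^{s+N}\ll(k+2)^{3n/2}$. Discard the components contained in $\{f=0\}$, and
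take the closures of the projections to $\bA^s$ of the others. Their union is
the closure of $B$, so the claim follows from (B3), (B2), and \eqref{eq:dimB}.
\end{proof}

\subsection{Squarefree solutions}

Proposition \ref{prop:rare} does not by itself let us neglect the classes with
very large $\sigma(\alpha)$, because for these $Z_\alpha$ may have small
codimension. The following shows that such large components consist of singular
curves.

\begin{proposition}\label{prop:rank}
If $\alpha\in W$ is non-trivial and $f\in Z_\alpha$ is squarefree, then
$d_f\Phi_\alpha$ has rank greater than $n/4-2g$.
\end{proposition}

\begin{proof}
Suppose that the rank $r$ is at most $n/4-2g$, and let the adele $a$ represent
$\alpha$. Let $R\subset H^0(\omega L)$ be the subspace annihilating the image of
$d_f\Phi_\alpha$, so that $\dim R\geq n/2+g-1-r>0$. Let $\fd$ be the base
divisor of $R$, and put $M=\omega L(-\fd)$. From
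$\dim R\leq\deg M+1=n/2+2g-1-\deg\fd$ we obtain
\begin{equation}\label{eq:degd}
\deg\fd\leq r+g\leq n/4-g.
\end{equation}

\medskip
\noindent\textbf{Claim.} \emph{The representative $a$ may be chosen so that
$a^pf^{k-1}$ is bounded by $\fd$.}

\begin{proof}[Proof of claim]
We use the base-point-free pencil trick. Two general elements of $R$ generate
$M$, and so give an exact sequence
\[
0\longrightarrow M^{-1}L^2\longrightarrow L^2\oplus L^2
\longrightarrow ML^2\longrightarrow0.
\]
As $\deg(M^{-1}L^2)\geq n/2-2g+2>2g-2$, this bundle has no $H^1$. Thus the
products $hv$, with $h\in R$ and $v\in\overline V$, span
$H^0(\omega L^3(-\fd))$. By \eqref{eq:differential} the adele $a^pf^{k-1}$ of
$L^{-3}$ pairs to zero with all of these, so by duality
\[
a^pf^{k-1}=B+\varepsilon',\qquad
\text{with $B$ rational and $\varepsilon'$ bounded by $\fd$}.
\]
By (D1) and (D2), $D_{k-1}(B)=-D_{k-1}(\varepsilon')$ is a global section of
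$\omega L^{-1}(2\fd)$. This bundle has negative degree by \eqref{eq:degd}, so
$D_{k-1}(B)=0$. By (D3) we have $B=\rho^pf^{k-1}$ with $\rho$ rational, and we
replace $a$ by $a-\rho$.
\end{proof}

Choose $a$ as in the claim, so that $a^pf^k$ is bounded by $\fd$ too. Suppose
that $a$ has a pole of order $\mu\geq1$ at some point. As $f$ is squarefree,
$a^pf^k$ has a pole there of order at least $p\mu-k>\mu$. It follows that
$a^pf^k-a$ is bounded by $\fd$, and that it has a pole wherever $a$ does.

Since $f\in Z_\alpha$, the adele $a^pf^k-a$ is the sum of a rational section and
an integral adele. The rational section is bounded by $\fd$, so lies in
$H^0(L^{-1}(\fd))$, which vanishes by \eqref{eq:degd}. Hence $a^pf^k-a$ is
integral, and therefore so is $a$. This says that $\alpha$ is trivial, a
contradiction.
\end{proof}

For a subset $Z\subset\overline V$, write $Z^{\sqf}$ for the set of squarefree
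elements of $V$ which lie in $Z$.

\begin{corollary}\label{cor:fibre}
If $\alpha\in W$ is non-trivial then
\[
\#Z_\alpha^{\sqf}\ll k^{n/2}q^{e(\sigma(\alpha))},\qquad\text{where}\quad
e(\sigma):=\min\left(\max(n/2,\sigma),\,3n/4\right).
\]
\end{corollary}

\begin{proof}
Consider an irreducible component of $Z_\alpha$ containing a squarefree $f$. By
Lemma \ref{lem:dimension} its dimension is at most $\max(N-s,\sigma(\alpha))$.
Its tangent space at $f$ lies in the kernel of $d_f\Phi_\alpha$, so by
Proposition \ref{prop:rank} its dimension is also at most $N-n/4+2g$. It thus
has dimension at most $e(\sigma(\alpha))+O(1)$, and we apply (B1) and (B2).
\end{proof}

\part{Averages}\label{part:averages}

In this final part we sum over $\alpha$ and sieve for squarefree $f$. We keep
the notation and assumptions of Part \ref{part:classes}, and also suppose that
$\theta=(k+2)q^{-1/36}<1$.

\section{Application to class groups}

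\subsection{An estimate on affine subspaces}

Theorem \ref{thm:main} will be deduced from the following, which also covers
congruence conditions to moduli whose degree is a small multiple of $n$.

\begin{theorem}\label{thm:affine}
For all sufficiently large $n$, and uniformly over all affine subspaces
$U\subset V$, we have
\[
\sum_{f\in U^{\sqf}}(\nu(f)-1)\ll\theta^{3n/2}q^n.
\]
\end{theorem}

\begin{proof}
Call a non-trivial class $\alpha\in W$ \emph{good} if $\sigma(\alpha)\leq n/3$,
and \emph{bad} otherwise. For $f\in V$ put
\[
w(f):=\sum_{\alpha\text{ good}}\left(\mathbf 1_{Z_\alpha}(f)-q^{-s}\right).
\]

\medskip
\noindent\textbf{Reduction 1.} \emph{It suffices to prove the estimate with
$w(f)$ in place of $\nu(f)-1$.}
\medskip

Let $b$ be the number of classes which are trivial or bad. As $\#W=q^s$,
\[
\nu(f)-1-w(f)=\sum_{\alpha\text{ bad}}\mathbf 1_{Z_\alpha}(f)-bq^{-s}.
\]
By Proposition \ref{prop:rare} we have $b\ll(k+2)^{3n/2}q^{4n/9}$, so the last
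term contributes $\ll(k+2)^{3n/2}q^{17n/18}$ when summed over all $f\in V$. By
Proposition \ref{prop:rare} and Corollary \ref{cor:fibre}, the bad classes
contribute at most
\[
\sum_{\alpha\text{ bad}}\#Z_\alpha^{\sqf}\ll
(k+2)^{2n}\sum_{n/3<\sigma\leq N}q^{\frac23(n-\sigma)+e(\sigma)}.
\]
For $n/3<\sigma\leq n/2$ the exponent is at most
$\frac49n+\frac12n=\frac{17}{18}n$. For $\sigma\geq n/2$ we have
$e(\sigma)=\min(\sigma,\frac34n)\leq\frac23\sigma+\frac14n$, so the exponent is
at most $\frac{11}{12}n$. The total error is therefore
\[
\ll n(k+2)^{2n}q^{17n/18}=n\theta^{2n}q^n\ll\theta^{3n/2}q^n.
\]

For an effective divisor $\fd$ on $X$, defined over $\bF_q$, let $\mu(\fd)$ be
its M\"obius function and put $V_\fd:=H^0(X,L^2(-2\fd))\subset V$. Define
\[
\lambda(f):=\sum_{\deg\fd\leq n/24}\mu(\fd)\,\mathbf 1_{V_\fd}(f).
\]

\medskip
\noindent\textbf{Reduction 2.} \emph{It suffices to prove the estimate for
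$\sum_{f\in U}\lambda(f)w(f)$.}
\medskip

For $f\neq0$, the same sum taken over all $\fd$ is $1$ if $f$ is squarefree and
$0$ otherwise. There are $\ll q^j$ effective divisors of degree $j$, and for
each of them $V_\fd$ has at most $q^{n-2j+1}$ non-zero elements. Treating $f=0$
separately, we obtain
\begin{equation}\label{eq:tail}
\sum_{f\in V}\left|\mathbf 1_{V^{\sqf}}(f)-\lambda(f)\right|
\ll q^{n/24}+\sum_{j>n/24}q^{n-j}\ll q^{23n/24}.
\end{equation}
A $p$-linear endomorphism of an $s$-dimensional vector space has at most $p^s$
fixed vectors, so $|w(f)|\leq p^s\ll(k+2)^{3n/2}$ for every $f\in V$. The error
made is therefore $\ll(k+2)^{3n/2}q^{23n/24}=\theta^{3n/2}q^n$.

\medskip
We now estimate the remaining sum. For large $n$ we have $n/3\leq N-s$, so
Theorem \ref{thm:count} applies to $Z_\alpha$ for every good $\alpha$. Each
$U\cap V_\fd$ is either empty or an affine subspace, and there are
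$\ll q^{n/2}$ good classes, so
\[
\sum_{f\in U\cap V_\fd}w(f)\ll
q^{n/2}\cdot(k+2)^{3n/2}q^{(n/2+n/3)/2}=(k+2)^{3n/2}q^{11n/12}.
\]
Summing over the $\ll q^{n/24}$ divisors $\fd$ which occur in $\lambda$ gives
the bound $(k+2)^{3n/2}q^{23n/24}=\theta^{3n/2}q^n$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Implied constants may now depend on $T$. Every quadratic extension of $F$ with
discriminant of degree $n>0$ has the form $K_f$, for a unique isomorphism class
of line bundles $L$ of degree $n/2$ and a squarefree $f\in H^0(X,L^2)$ which is
unique up to $(\bF_q^\times)^2$. It is thus enough to prove the formula,
uniformly in $L$, for the average over those squarefree $f$ which satisfy the
local conditions.

As $p$ is odd, the algebra $K_f\otimes_FF_v$ is determined by the image of $f$
in $L^2/L^2(-2v)$. This image is non-zero, and each quadratic \'etale algebra
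arises from some non-zero element. For large $n$ the map
$V\to H^0(L^2/L^2(-2T))$ is surjective. So the $f$ in question form a disjoint
union of at least one set $U^{\sqf}$, where $U$ is a fibre of this map over an
element which is non-zero at every $v\in T$.

Fix such a $U$. If the support of $\fd$ meets $T$ then $U\cap V_\fd$ is empty.
If it does not, and $\deg\fd\leq n/24$, then for large $n$ Riemann--Roch gives
$\#(U\cap V_\fd)=q^{-2\deg\fd}\#U$. By \eqref{eq:tail} it follows that
\[
\#U^{\sqf}=\#U\prod_{v\notin T}(1-q^{-2\deg v})+O(q^{23n/24})\gg q^n.
\]
By Theorem \ref{thm:affine} the average of $\nu$ over $U^{\sqf}$ is therefore
$1+O(\theta^{3n/2})$. We have $u(f)=u$ on this set, so Lemma \ref{lem:cft}
finishes the proof.
\end{proof}

\subsection{Example: hyperelliptic curves}

Take $F=\bF_q(x)$ and $S=T=\{\infty\}$. If $f\in\bF_q[x]$ is squarefree then
$\Cl_S(F(\sqrt f))$ is the ideal class group of $\bF_q[x][\sqrt f]$, on which
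the involution acts by $-1$. Let $\mathcal H_m$ be the set of monic squarefree
polynomials of degree $m$. For odd $m$ this is in bijection with $\cK_{m+1}$ for
the choice $K_\infty=F_\infty(\sqrt x)$, and for even $m$ with $\cK_m$ for the
split choice. Under the hypotheses of Theorem \ref{thm:main} we find
\[
\frac{1}{\#\mathcal H_m}\sum_{f\in\mathcal H_m}
\#\mathrm{Surj}\left(\Cl(\bF_q[x][\sqrt f]),\bZ/p\right)
=O(\theta^{3m/2})+
\begin{cases}1&\text{if $m$ is odd,}\\ 1/p&\text{if $m$ is even.}\end{cases}
\]
This is the formula of Landesman--Levy \cite{LL24} for the group $H=\bZ/p$,
which their hypotheses exclude. For odd $m$ the class group is the group of
$\bF_q$-points of the Jacobian of $y^2=f(x)$. So this Jacobian has on average
two rational $p$-torsion points, in agreement with the model of \cite{CEZB13},
and by Corollary \ref{cor:main} its number of rational points is prime to $p$
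for a proportion at least $\frac{p-2}{p-1}-o(1)$ of all $f$.

\subsection{Example: tame dihedral extensions}

Take $S=T=\varnothing$. A Galois extension of $F$ whose group is dihedral of
order $2p$ is tamely ramified precisely when it is unramified over its quadratic
subfield $K$. For given $K$, such extensions correspond to the
$(\#\Cl_\varnothing(K)^-[p]-1)/(p-1)$ subgroups of index $p$ in
$\Cl_\varnothing(K)^-$. Under the hypotheses of Theorem \ref{thm:main}, the
number of tame dihedral extensions of degree $2p$ whose reduced branch divisor
has even degree $n$ is therefore
\[
\frac{\#\cK_n}{p-1}\left(1+O(\theta^{3n/2})\right).
\]

\end{document}
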